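\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,total={5.8in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Cube}{\textsc{Cube-PCSP}$(r)$\xspace}
\newcommand{\SCube}{\textsc{Signed-Cube-PCSP}$(r)$\xspace}

\begin{document}

\title{Linear programming can solve a promise CSP\\ that has no robust algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a promise constraint satisfaction problem, each constraint has a strong form and a weak form. An algorithm is {\em robust} if it weakly satisfies a $(1-f(\eps))$-fraction of the constraints whenever a $(1-\eps)$-fraction can be strongly satisfied, where $f(\eps)\to0$ as $\eps\to0$. Brakensiek, Guruswami and Sandeep conjectured that a robust algorithm exists exactly when the basic semidefinite program solves the problem on satisfiable instances, as is the case for ordinary CSPs. We disprove this conjecture, assuming $\mathsf P\ne\mathsf{NP}$. For every $\delta>0$ we give a Boolean promise CSP with one relation that is solved even by the basic {\em linear} program, but for which it is NP-hard, for every $\eps>0$, to weakly satisfy a $\delta$-fraction of the constraints of a $(1-\eps)$-satisfiable instance. The linear program is rounded using 2-adic digits, and the hardness is by a reduction from unique games. We also show that no other relaxation can replace the semidefinite program in the conjecture, and that the failure is one of measurability: a Borel rounding of the linear program always gives arbitrarily small loss.
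\end{abstract}

\section{Introduction}

Following Zwick~\cite{Zwi98}, we say that an algorithm for a constraint satisfaction problem (CSP) is {\em robust} if it runs in polynomial time and violates at most an $f(\eps)$-fraction of the constraints of any $(1-\eps)$-satisfiable instance, for a loss function $f$ that tends to $0$ with $\eps$. The loss can be very small. M\'eot, de Mesmay, M\"uhlenthaler and Newman~\cite{MdMMN21} obtain $\eps+O(\eps^2)$ for {\sc Unique-Games} on complete graphs, in contrast with the loss $O(\sqrt{\eps\log q})$ that semidefinite programming gives on general graphs with $q$ labels~\cite{CMM06}. At the other extreme, linear equations modulo $2$ have no robust algorithm unless $\mathsf P=\mathsf{NP}$~\cite{Has01}.

The basic question is which problems have a robust algorithm at all. For ordinary CSPs it was answered by Barto and Kozik~\cite{BK16}, and the answer can be read off from satisfiable instances: a robust algorithm exists exactly when feasibility of the basic semidefinite program (SDP) decides satisfiability. Brakensiek, Guruswami and Sandeep~\cite{BGS23} conjectured that the same criterion holds for all {\em promise} CSPs. In this article we show that it does not, and that no criterion of this kind does.

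A promise CSP is given by finite domains $A$ and $B$ and finitely many pairs of nonempty relations $P\subseteq A^k$, $Q\subseteq B^k$, such that some map $A\to B$ sends every $P$ into its partner $Q$. An instance is a list of constraints with weights summing to $1$. Each constraint applies one of the pairs to a tuple of variables, not necessarily distinct. The {\em strong value} is the largest weight of constraints that an assignment into $A$ places in $P$. The {\em weak value} is defined in the same way with $B$ and $Q$. A robust algorithm must find a weak assignment of value $1-f(\eps)$ when the strong value is at least $1-\eps$. A relaxation {\em solves} the problem if every instance on which it is feasible has weak value $1$.

We now define our example. Let $\Phi=\{-1,1\}^r$, a group under coordinatewise multiplication, and let $\Omega=\{0,1\}^3$. A {\em random cube} is the family
\[
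\phi_\omega=\phi\, h_1^{\omega_1}h_2^{\omega_2}h_3^{\omega_3}\qquad(\omega\in\Omega),
\]
where $\phi,h_1,h_2,h_3\in\Phi$ are uniform and independent. For $F:\Phi\to\mathbb R$, put
\[
N(F)=\Ex\prod_{\omega\in\Omega}F(\phi_\omega),\qquad F^{\odd}(\phi)=\frac{F(\phi)-F(-\phi)}2 .
\]
Thus $N(F)\ge0$ is the eighth power of the Gowers $U^3$ norm. We view a function $\Phi\to\{-1,1\}$ as a Boolean tuple of length $2^r$, and set
\[
P_r=\{\phi\mapsto\phi(z): z\in[r]\},\qquad
Q_r=\{F:\Phi\to\{-1,1\} : N(F^{\odd})\ge 2^{-8}\}.
\]
Every $F\in P_r$ has $N(F^\odd)=1$, so $P_r\subseteq Q_r$.

\begin{problem}[\Cube]
Given Boolean variables and constraints of the form $(x_\phi)_{\phi\in\Phi}$, such that some assignment places every constraint in $P_r$, find an assignment that places every constraint in $Q_r$.
\end{problem}

Boolean promise CSPs are often studied with negations allowed, so we also consider that version.

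\begin{problem}[\SCube]
The same as \Cube, except that each $x_\phi$ may be a variable or its negation.
\end{problem}

\subparagraph*{Our results.}
Our main result is the following.

\begin{theorem}\label{T:main}
For every $\delta>0$ there is an $r$ such that:
\begin{enumerate}
\item The basic linear program solves \Cube, and the basic SDP solves both \Cube and \SCube.
\item For every $\eps>0$, it is NP-hard to distinguish instances of \Cube of strong value at least $1-\eps$ from instances of weak value less than $\delta$.
\end{enumerate}
In particular, unless $\mathsf P=\mathsf{NP}$, neither problem has a robust algorithm.
\end{theorem}

Part 1 is proved in Section~\ref{sec:round} and Part 2 in Section~\ref{sec:hard}. The conjecture of~\cite{BGS23} therefore fails on the Boolean domain, with or without negations. It even fails for a problem with symmetric polymorphisms of every arity. Note that $r$ does not depend on $\eps$. We have not tried to keep $r$ small, and our proof needs it to be very large.

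One might try to repair the conjecture by using a different relaxation, or a different algebraic condition of the same form. In Section~\ref{sec:relax} we rule this out: any relaxation that solves every robustly solvable promise CSP also solves \Cube. In the same section we identify what goes wrong. If the basic linear program can be rounded by a Borel map, then the loss can be made arbitrarily small by taking $\eps$ small. For \Cube, rounding maps exist but none is measurable.

\subparagraph*{Background on Unique-Games.}
A unique game with $R$ labels is a bipartite multigraph $(U,V,E)$ with a permutation $\pi_{uv}$ of $[R]$ on each edge. A labeling $\ell$ satisfies $uv$ if $\ell(v)=\pi_{uv}(\ell(u))$, and the value of the game is the largest fraction of satisfied edges. The following statement was conjectured by Khot~\cite{Kho02} and proved in a recent preprint~\cite{OAI26}.

\begin{theorem}[\cite{OAI26}]\label{T:ug}
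For every $\eta>0$ there is an $R$ such that it is NP-hard to distinguish unique games with $R$ labels of value at least $1-\eta$ from those of value at most $\eta$.
\end{theorem}

We use only this statement. Without it, Part 2 of Theorem~\ref{T:main} holds under the Unique Games Conjecture, which is the setting of the hardness results in~\cite{BGS23}.

\subparagraph*{Previous results.}
The theorem of Barto and Kozik~\cite{BK16} confirmed a conjecture of Guruswami and Zhou~\cite{GZ12}. Robust algorithms based on linear programming were given in~\cite{KOT12,DK13}. For promise CSPs, the basic linear program solves a problem if and only if it has symmetric polymorphisms of every arity~\cite{BBKO21}.

The closest earlier work is~\cite{BGS23}. It gives robust algorithms for Boolean problems with majority or alternating threshold polymorphisms, and a matching hardness result for pairs of symmetric Boolean predicates. The hardness is obtained through Raghavendra's theorem~\cite{Rag08}, from instances that have a feasible SDP and no weak solution. Our problems have no such instances. Brakensiek, Ciardo, Guruswami, Potechin and \v Zivn\'y~\cite{BCG26} sharpen the bounds on the loss and show that robustness is preserved when equality constraints are added. As far as we know, the conjecture has remained open until now.

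Several of our ingredients are borrowed. Coloring numbers by their last nonzero $p$-adic digit goes back to Rado~\cite{Rad33}. Fox and Radoi\v ci\'c~\cite{FR05} observed that such colorings of the reals can do what no measurable coloring can, and this suggested our construction. The link between Gowers norms and influences is due to Samorodnitsky and Trevisan~\cite{ST09}. Lemma~\ref{L:replace} is a simple case of the replacement method as used by Mossel~\cite{Mos10}, and the long code reduction and its decoding follow~\cite{KKMO07}. What is new is the pair $(P_r,Q_r)$, its rounding, and a test whose distribution on $P_r$ is itself drawn from a continuous family.

\section{Rounding Algorithm for \Cube}\label{sec:round}

Let $\Delta_r$ be the simplex of probability vectors on $[r]$. The basic linear program has a number $\mu_x$ for each variable and a vector $w^C\in\Delta_r$ for each constraint $C=(x_\phi)_{\phi\in\Phi}$, subject to
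\begin{equation}\label{LP}
\mu_{x_\phi}=\ip{w^C}{\phi}\qquad\text{for all }\phi\in\Phi .
\end{equation}
It is feasible when the strong value is $1$.

Write a nonzero rational number as $t=2^ka/b$ with $k\in\mathbb Z$ and $a,b$ odd. Define $\chi(t)=1$ if $a\equiv b \pmod 4$ and $\chi(t)=-1$ otherwise. Then $\chi$ is multiplicative, $\chi(2)=1$ and $\chi(-1)=-1$. We also set $\chi(0)=1$. On the positive integers, $\chi$ is the paperfolding sequence.

\bigskip\noindent
\fbox{\parbox{0.96\textwidth}{
{\bf Rounding Algorithm}

\smallskip
{\it Input:} An instance of \Cube for which \eqref{LP} is feasible.
\begin{itemize}
\item[1.] Compute a rational solution of \eqref{LP}.
\item[2.] Assign the value $\chi(\mu_x)$ to each variable $x$.
\end{itemize}}}
\bigskip

\begin{theorem}\label{T:round}
For every $r$, the Rounding Algorithm runs in polynomial time and weakly satisfies every constraint.
\end{theorem}

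Since $w^C\ne0$, the theorem is immediate from the next lemma. The lemma also shows that $\chi(x_1+\dots+x_n)$ is a polymorphism for every $n$.

\begin{lemma}\label{L:pattern}
For every nonzero $\lambda\in\mathbb Q^r$, the function $F(\phi)=\chi(\ip\lambda\phi)$ belongs to $Q_r$.
\end{lemma}

\begin{proof}
Scaling $\lambda$ by a nonzero rational multiplies $F^\odd$ by $\pm1$, which does not change $N(F^\odd)$. So we may assume that $\lambda\in\mathbb Z^r$ and that some $\lambda_z$ is odd. Put $t(\phi)=\ip\lambda\phi$ if $\sum_z\lambda_z$ is odd, and $t(\phi)=\ip\lambda\phi/2$ otherwise. In both cases $t$ is integer valued and
\[
t(\phi)=a_0+\sum_z a_zb_z(\phi),\qquad\text{where } a_0,a_z\in\mathbb Z,\quad b_z(\phi)=\frac{1-\phi(z)}2 .
\]
In the first case $t$ is always odd. In the second case it is odd for half of the $\phi$, because flipping a coordinate with $\lambda_z$ odd changes its parity.

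Let $\Theta=i^{\,t}$. If $t(\phi)$ is odd, then $F^\odd(\phi)=\chi(t(\phi))=\operatorname{Im}\Theta(\phi)=\pm1$. If $t(\phi)$ is even, then $\operatorname{Im}\Theta(\phi)=0$. Hence
\[
|\Ex\, F^\odd\Theta|\ \ge\ \Ex\,F^\odd\operatorname{Im}\Theta\ \ge\ \tfrac12 .
\]

For any cube, $\sum_\omega(-1)^{|\omega|}b_z(\phi_\omega)$ equals $\pm4$ if $h_1(z)=h_2(z)=h_3(z)=-1$, and equals $0$ otherwise. Therefore $\prod_\omega\mathcal C^{|\omega|}\Theta(\phi_\omega)=1$, where $\mathcal C$ denotes complex conjugation. Every $G:\Phi\to\mathbb C$ satisfies $\Ex\prod_\omega\mathcal C^{|\omega|}G(\phi_\omega)\ge|\Ex\, G|^8$, by the monotonicity of the Gowers norms~\cite[Chapter 11]{TV06}. Taking $G=F^\odd\Theta$ gives $N(F^\odd)\ge2^{-8}$.
\end{proof}

\subsection{Extension to \SCube}

With negations, the linear program may set every $\mu_x$ to $0$, and we turn to the SDP. It has a unit vector $v_0$ and a unit vector $v_x$ for each variable, with $v_{-x}=-v_x$. For each constraint it has a vector $w\in\Delta_r$ such that, for all $\phi,\psi\in\Phi$,
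\[
\ip{v_0}{v_{x_\phi}}=\ip w\phi,\qquad \ip{v_{x_\phi}}{v_{x_\psi}}=\sum_z w_z\,\phi(z)\psi(z).
\]

\begin{theorem}\label{T:sdp}
For every $r$, the basic SDP solves \SCube, and hence also \Cube.
\end{theorem}

\begin{proof}
Take a feasible solution. The span of the vectors $v_x$ over $\mathbb Q$ is a finite-dimensional rational vector space, and each $v_x$ is nonzero. So there is a $\mathbb Q$-linear map $L$ from this space to $\mathbb Q$ with $L(v_x)\ne0$ for all $x$. Assign $\chi(L(v_x))$ to $x$. The literal $-x$ then has the value $\chi(L(v_{-x}))$.

Fix a constraint. The vectors $v_{x_\phi}$ have the same Gram matrix as the vectors $(\sqrt{w_z}\,\phi(z))_{z\in[r]}$, so the two families satisfy the same linear relations. It follows that
\[
v_{x_\phi}=\sum_z\phi(z)\,u_z,\qquad\text{where } u_z=2^{-r}\sum_{\psi\in\Phi}\psi(z)\,v_{x_\psi}.
\]
Thus $L(v_{x_\phi})=\ip\lambda\phi$ with $\lambda_z=L(u_z)$. The left side is nonzero, so $\lambda\neq0$ and Lemma~\ref{L:pattern} applies.
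\end{proof}

Theorems~\ref{T:round} and~\ref{T:sdp} prove Part 1 of Theorem~\ref{T:main}.

\section{NP-Hardness}\label{sec:hard}

In this section we prove Part 2 of Theorem~\ref{T:main}. A bit is {\em $\mu$-biased} if it takes values in $\{-1,1\}$ and has mean $\mu$. A string is $\mu$-biased if its bits are independent and $\mu$-biased.

\subsection{The Reduction}

We start from a unique game $(U,V,E)$ with $R$ labels and a rational noise rate $\gamma\in(0,1)$. The new instance has a variable $(v,y)$ for each $v\in V$ and $y\in\{-1,1\}^R$. The weight of a constraint is the probability that the following procedure outputs it.

\bigskip\noindent
\fbox{\parbox{0.96\textwidth}{
{\bf Constraint Sampler}
\begin{itemize}
\item[1.] Pick $u\in U$ with probability proportional to its degree. Pick $w$ uniformly from the simplex $\Delta_r$. Pick $z_1,\dots,z_R\in[r]$ independently according to $w$.
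\item[2.] For each $\phi\in\Phi$, let $\mu_\phi=\ip w\phi$ and $x^\phi=(\phi(z_1),\dots,\phi(z_R))$.
\item[3.] Independently for each $\phi$, obtain $\tilde x^\phi$ from $x^\phi$ by replacing each bit, independently with probability $\gamma$, by a fresh $\mu_\phi$-biased bit.
\item[4.] Independently for each $\phi$, pick a random edge $uv$ at $u$. Put the variable $(v,y)$ in position $\phi$, where $y_{\pi_{uv}(j)}=\tilde x^\phi_j$ for all $j$.
\end{itemize}}}
\bigskip

For fixed $r$, $R$ and $\gamma$ there are polynomially many outcomes. Given $w$, the probability of each outcome is a polynomial in $w$ of bounded degree with rational coefficients. So the weights are rational and can be computed in polynomial time.

\begin{lemma}\label{L:complete}
If the game has value at least $1-\eta$, then the strong value is at least $1-2^r(\eta+\gamma)$.
\end{lemma}

\begin{proof}
Given a labeling $\ell$ of value at least $1-\eta$, assign $y_{\ell(v)}$ to $(v,y)$. Position $\phi$ receives $\phi(z_{\ell(u)})$, unless its edge is violated or bit $\ell(u)$ is resampled. This has probability at most $\eta+\gamma$. If it happens at no position, the constraint lies in $P_r$.
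\end{proof}

The intuition for the soundness is as follows. An assignment that singles out no label can use two features of a string, namely its bias and its Gaussian fluctuations. Along a random cube, the fluctuations of the eight strings are almost independent. Because $w$ is random, the eight biases are also almost independent and symmetric, and this holds in total variation. So the product that defines $N(F^\odd)$ has mean close to $0$. It is essential that $w$ is continuous. If $w$ took finitely many rational values, the biases would form an exact solution of \eqref{LP}, and rounding them would weakly satisfy almost everything.

We need some notation. For $g:\{-1,1\}^R\to[-1,1]$, let $T_\mu g(x)=\Ex\, g(\tilde x)$, where $\tilde x$ is obtained from $x$ as in Step 3 with bias $\mu$. Let
\[
D_jg(x)=\frac{g(x^{j\leftarrow1})-g(x^{j\leftarrow-1})}2,\qquad
\theta_\mu(g)=\sum_{j=1}^R\|D_jT_\mu g\|_{3,\mu}^3,
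\]
where $\|\cdot\|_{p,\mu}$ is the $L^p$ norm on $\mu$-biased strings.

Fix an assignment, viewed as functions $f_v:\{-1,1\}^R\to\{-1,1\}$, and let $g_v(y)=(f_v(y)-f_v(-y))/2$. For $u\in U$, let $f_u(x)$ and $g_u(x)$ be the averages of $f_v(y)$ and $g_v(y)$ over a random edge $uv$ at $u$, where $y_{\pi_{uv}(j)}=x_j$. Then $g_u$ is the odd part of $f_u$. Expectations over $u$ use the distribution of Step 1.

We prove the hardness via the following two lemmas.

\begin{lemma}\label{L:main}
There is a sequence $\zeta_r\to0$, independent of $\gamma$ and of the game, such that the weight $W$ of the constraints weakly satisfied by any assignment obeys
\[
2^{-8}\,W\le\zeta_r+2^{12}\max_{|\mu|\le1/2}\Ex_u\,\theta_\mu(g_u).
\]
\end{lemma}

\begin{lemma}\label{L:decode}
For all $\tau,\gamma\in(0,1)$ there is an $\eta_0>0$, independent of $R$, such that if $\Ex_u\theta_\mu(g_u)\ge\tau$ for some $|\mu|\le1/2$, then the game has value at least $\eta_0$.
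\end{lemma}

Lemma~\ref{L:main} is proved in the next subsection. Lemma~\ref{L:decode} is a standard decoding argument, and its proof is in Appendix~\ref{app:decode}.

\begin{proof}[Proof of Theorem~\ref{T:main}, Part 2]
We may assume $\delta,\eps<1$. Choose $r$ with $\zeta_r\le2^{-9}\delta$. Given $\eps$, choose a rational $\gamma\le2^{-r-1}\eps$, and take $\eta_0$ from Lemma~\ref{L:decode} with $\tau=2^{-21}\delta$. Apply the reduction to the games of Theorem~\ref{T:ug} with $\eta<\min(\eta_0,2^{-r-1}\eps)$.

If the game has value at least $1-\eta$, the strong value is at least $1-\eps$ by Lemma~\ref{L:complete}. If the weak value is at least $\delta$, then Lemma~\ref{L:main} gives a $\mu$ with $|\mu|\le 1/2$ and $\Ex_u\theta_\mu(g_u)\ge\tau$. By Lemma~\ref{L:decode}, the game then has value greater than $\eta$.
\end{proof}

\subsection{Analysis of the Soundness}

For a distribution $\nu$ on $\{-1,1\}^\Omega$, we write $\Ex_\nu$ for the expectation over eight strings $(x^\omega)_{\omega\in\Omega}$ of length $R$ whose columns $(x_j^\omega)_{\omega}$ are drawn independently from $\nu$. We write $\hat\nu(S)$ for the mean of $\prod_{\omega\in S}y_\omega$ under $y\sim\nu$, and $\mu_\omega=\hat\nu(\{\omega\})$. Each $x^\omega$ is $\mu_\omega$-biased. In the next two lemmas, $G_\omega:\{-1,1\}^R\to[-1,1]$ are arbitrary functions.

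\begin{lemma}\label{L:replace}
If $\hat\nu(S)=\hat\nu'(S)$ whenever $|S|\le2$, then
\[
\Big|\Ex_\nu\prod_\omega G_\omega(x^\omega)-\Ex_{\nu'}\prod_\omega G_\omega(x^\omega)\Big|\le2^9\sum_\omega\sum_j\|D_jG_\omega\|_{3,\mu_\omega}^3 .
\]
\end{lemma}

\begin{proof}
Switch the columns from $\nu$ to $\nu'$ one at a time. Each $x^\omega$ stays $\mu_\omega$-biased throughout. When column $j$ is switched, write $G_\omega=A_\omega+x_j^\omega D_jG_\omega$. Both $A_\omega$ and $D_jG_\omega$ are bounded by $1$ in absolute value and do not depend on column $j$. Expanding the product shows that the expectation changes by
\[
\sum_{S\subseteq\Omega}\big(\hat\nu'(S)-\hat\nu(S)\big)\;\Ex\Big[\prod_{\omega\in S}D_jG_\omega\prod_{\omega\notin S}A_\omega\Big].
\]
Only sets with $|S|\ge3$ contribute. For such a set, bound all but three of the derivative factors, and all the $A_\omega$, by $1$. By H\"older's inequality the term is at most $2\sum_\omega\|D_jG_\omega\|_{3,\mu_\omega}^3$ in absolute value. There are fewer than $2^8$ terms.
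\end{proof}

Define $\beta(\nu)=\sum_{1\le|S|\le2}|\hat\nu(S)|$.

\begin{lemma}\label{L:decouple}
If $\beta=\beta(\nu)\le1/2$, then
\[
\Big|\Ex_\nu\prod_\omega G_\omega(x^\omega)-\prod_\omega\Ex_\nu G_\omega(x^\omega)\Big|\le8\sqrt{2\beta}+2^9\sum_\omega\sum_j\|D_jG_\omega\|_{3,\mu_\omega}^3 .
\]
\end{lemma}

\begin{proof}
Let $\nu'$ have density $1+\sum_{1\le|S|\le2}\hat\nu(S)\prod_{\omega\in S}y_\omega$ with respect to the uniform distribution. This density is at least $1-\beta$, and $\nu'$ has the same moments of order at most $2$ as $\nu$. By Lemma~\ref{L:replace}, it suffices to prove the bound $8\sqrt{2\beta}$ for $\nu'$.

Let $\nu_0$ be the product distribution with means $\mu_\omega$. Its density is at most $\prod_\omega(1+|\mu_\omega|)\le e^\beta$. Since $(1-\beta)e^{-\beta}\ge1-2\beta$, we can write
\[
\nu'=(1-2\beta)\nu_0+2\beta\nu_1,
\]
where $\nu_1$ is a distribution that also has means $\mu_\omega$.

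Generate the strings by putting each $j$ in a set $J$ with probability $2\beta$, drawing the columns in $J$ from $\nu_1$, and drawing the others from $\nu_0$. Given $J$ and the columns in $J$, the eight strings are independent. Hence $\Ex_{\nu'}\prod_\omega G_\omega=\Ex\prod_\omega Y_\omega$, where $Y_\omega=\Ex[G_\omega\mid J,x^\omega_J]$.

For every $J$, the string $x^\omega$ is $\mu_\omega$-biased. In the $\mu_\omega$-biased Fourier expansion of $G_\omega$, the function $Y_\omega$ retains exactly the sets contained in $J$. So
\[
\Ex\,(Y_\omega-\Ex\, G_\omega)^2=\sum_{K\ne\emptyset}(2\beta)^{|K|}\,\widehat{G_\omega}(K)^2\le2\beta .
\]
All $Y_\omega$ and $\Ex\, G_\omega$ lie in $[-1,1]$, so we may replace each $Y_\omega$ by $\Ex\, G_\omega$ in turn, at a cost of at most $\sqrt{2\beta}$ each.
\end{proof}

It remains to control the biases. We use Prokhorov's form of the central limit theorem~\cite[Section 19]{BR76}. It says the following. Let $X_1,X_2,\dots$ be i.i.d.\ in $\mathbb R^d$, with mean zero and nonsingular covariance $\Sigma$, and suppose that the law of $X_1+\dots+X_k$ has a nonzero absolutely continuous part for some $k$. Then $r^{-1/2}(X_1+\dots+X_r)$ converges to $\mathcal N(0,\Sigma)$ in total variation.

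\begin{lemma}\label{L:types}
There is a sequence $\sigma_r\to0$ such that every odd Lebesgue measurable function $m:[-1,1]\to[-1,1]$ that is Borel satisfies
\[
\Big|\Ex\prod_{\omega\in\Omega}m(\ip w{\phi_\omega})\Big|\le\sigma_r,
\]
where $w$ is uniform in $\Delta_r$ and $(\phi_\omega)$ is an independent random cube.
\end{lemma}

\begin{proof}
Write $w_z=e_z/\sum_{z'}e_{z'}$, where the $e_z$ are independent exponential variables of mean $1$. The vectors $\xi_z=(\phi_\omega(z))_{\omega\in\Omega}$ are i.i.d., and the entries of each are pairwise independent uniform signs. Put
\[
Y=\big(Y_*,(Y_\omega)_{\omega\in\Omega}\big)=\sum_{z=1}^re_z\,(1,\xi_z)\in\mathbb R^9,
\]
so that $\ip w{\phi_\omega}=Y_\omega/Y_*$.

Each summand has mean $(1,0,\dots,0)$ and covariance $\operatorname{diag}(1,2,\dots,2)$. The second moment matrix of $(1,\xi_z)$ is the identity, so its possible values span $\mathbb R^9$. With positive probability the first nine of these vectors are linearly independent, and given this, the sum of the first nine summands has a density. So Prokhorov's theorem applies to $(Y-\Ex\, Y)/\sqrt r$.

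Let $Y'$ be $Y$ with the sign of $Y_{000}$ reversed. The limiting Gaussian is invariant under this reflection, and the reflection fixes $\Ex\, Y$. So the total variation distance $\sigma_r$ between $Y$ and $Y'$ tends to $0$. The function $H(Y)=\prod_\omega m(Y_\omega/Y_*)$ is bounded by $1$ and satisfies $H(Y')=-H(Y)$. Therefore $|\Ex\, H(Y)|=\frac12|\Ex\, H(Y)-\Ex\, H(Y')|\le\sigma_r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:main}]
Let $F:\Phi\to\{-1,1\}$ be the tuple that the assignment gives to a random constraint. Since $N\ge0$, we have
\begin{equation}\label{E:start}
2^{-8}\,W\le\Ex\,N(F^\odd)=\Ex\prod_\omega F^\odd(\phi_\omega),
\end{equation}
where the cube is independent of the constraint.

Given the choices in Step 1, the values $F(\phi)$ are independent, with means $T_{\mu_\phi}f_u(x^\phi)$. Since $x^{-\phi}=-x^\phi$ and $\mu_{-\phi}=-\mu_\phi$, the conditional mean of $F^\odd(\phi)$ is $T_{\mu_\phi}g_u(x^\phi)$.

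Call a cube {\em degenerate} if the sixteen points $\pm\phi_\omega$ are not distinct. This requires one of the seven nonempty products of $h_1,h_2,h_3$ to be a constant vector, so it has probability at most $14\cdot2^{-r}$.

Now fix $u$, $w$ and the cube. Let $\nu$ be the law of $(\phi_\omega(z))_\omega$ for $z\sim w$. Its means are $\mu_\omega=\ip w{\phi_\omega}$. Put $\beta=\beta(\nu)$, and let $m_u(\mu)$ be the mean of $g_u$ on $\mu$-biased strings. Since $g_u$ is odd, $m_u$ is an odd polynomial, and it maps $[-1,1]$ into itself. Define
\[
\Pi=\Ex\Big[\prod_\omega F^\odd(\phi_\omega)\ \Big|\ u,w,\text{cube}\Big],\qquad M=\prod_\omega m_u(\mu_\omega).
\]
If the cube is not degenerate, then $\Pi=\Ex_\nu\prod_\omega G_\omega(x^\omega)$ with $G_\omega=T_{\mu_\omega}g_u$. Also $\Ex_\nu G_\omega(x^\omega)=m_u(\mu_\omega)$. We claim that in all cases
\begin{equation}\label{E:pointwise}
|\Pi-M|\le2\cdot\mathbf 1[\text{degenerate}]+8\sqrt{2\beta}+2^9\sum_{\omega:\,|\mu_\omega|\le1/2}\theta_{\mu_\omega}(g_u).
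\end{equation}
If the cube is degenerate or $\beta>1/2$, this holds because $|\Pi-M|\le2$. Otherwise every $|\mu_\omega|$ is at most $1/2$, and \eqref{E:pointwise} is Lemma~\ref{L:decouple}.

Finally we average. For each of the $36$ sets $S$ with $1\le|S|\le2$, we have $\hat\nu(S)=\ip w\psi$, where $\psi=\prod_{\omega\in S}\phi_\omega$ is uniform in $\Phi$ and independent of $w$. Hence $\Ex\,\hat\nu(S)^2=\Ex\|w\|_2^2=2/(r+1)$, and
\[
\Ex\,\beta\le36\sqrt{2/(r+1)} .
\]
The vertex $u$ is independent of $w$ and of the cube. So $|\Ex\, M|\le\sigma_r$ by Lemma~\ref{L:types}, and the last term of \eqref{E:pointwise} has mean at most $2^{12}\max_{|\mu|\le1/2}\Ex_u\theta_\mu(g_u)$. Together with \eqref{E:start}, this proves the lemma with
\[
\zeta_r=28\cdot2^{-r}+8\sqrt{72}\,\Big(\frac2{r+1}\Big)^{1/4}+\sigma_r . \qedhere
\]
\end{proof}

\section{Relaxations and Robustness}\label{sec:relax}

Whether a relaxation is feasible depends only on the instance and on the strong relations. This is true of linear and semidefinite programs, their hierarchies, local consistency and integer linear equations. So we define a {\em test} to be an arbitrary class of instances, which we call accepted. A test solves a promise CSP if every accepted instance has weak value $1$.

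\begin{theorem}\label{T:notest}
If a test solves every promise CSP with strong relation $P_r$ that has a robust algorithm, then it solves \Cube. Hence, unless $\mathsf P=\mathsf{NP}$, for large $r$ no test solves exactly those promise CSPs with strong relation $P_r$ that have a robust algorithm.
\end{theorem}

\begin{proof}
For $k\ge1$, let $B_k$ be the set of multiples of $1/k$ in $[-1,1]$. Let $Q^{(k)}$ consist of the functions $F:\Phi\to B_k$ for which some $w\in\Delta_r$ satisfies $|F(\phi)-\ip w\phi|\le1/k$ for all $\phi$. Then $P_r\subseteq Q^{(k)}$.

The promise CSP $(P_r,Q^{(k)})$ has a robust algorithm. Relax \eqref{LP} to $|\mu_{x_\phi}-\ip{w^C}\phi|\le t_C$ with $\mu_x\in[-1,1]$, and minimize the weighted sum of the $t_C$. If the strong value is at least $1-\eps$, the optimum is at most $2\eps$. Round each $\mu_x$ to a nearest point of $B_k$. This satisfies every constraint with $t_C\le1/(2k)$, so the loss is at most $4k\eps$.

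An accepted instance therefore has a weak solution for every $Q^{(k)}$. These solutions, together with their vectors $w$, lie in a compact set, and any limit point as $k\to\infty$ satisfies \eqref{LP}. By Theorem~\ref{T:round}, the instance has weak value $1$ in \Cube. The last statement follows from Theorem~\ref{T:main}.
\end{proof}

This covers algebraic criteria of the usual form as well. For a minion $\mathcal M$, the existence of a minion homomorphism from $\mathcal M$ to the polymorphisms of a promise CSP is equivalent to the problem being solved by one particular test. That test accepts the instances that map to the free structure of $\mathcal M$ (see~\cite[Section 4]{BBKO21}, together with compactness). So no minion characterizes robust satisfiability, unless $\mathsf P=\mathsf{NP}$.

We end with a positive result, for an arbitrary promise CSP. Let $\Delta_A$ be the simplex of distributions on $A$. Call a tuple in $\Delta_A^k$ {\em exact} for $P$ if it is the tuple of marginals of a distribution on $P$. A {\em rounding map} is a map $c:\Delta_A\to B$ that sends every exact tuple for $P$ into $Q$, for each pair $(P,Q)$. By compactness, the basic linear program solves the problem if and only if a rounding map exists.

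\begin{theorem}\label{T:borel}
If a promise CSP has a Borel rounding map, then for every $\delta>0$ there are an $\eps>0$ and a polynomial-time algorithm that finds a weak assignment of value at least $1-\delta$ on every instance of strong value at least $1-\eps$.
\end{theorem}

The proof is in Appendix~\ref{app:borel}. For \Cube with $\sigma_r<2^{-8}$, no rounding map is Borel, and this needs no complexity assumption. Indeed, identify $\Delta_A$ with $[-1,1]$, and suppose that $c$ is a Borel rounding map with odd part $m$. Then $\Ex\prod_\omega m(\ip w{\phi_\omega})\ge2^{-8}$ for every fixed $w$, which contradicts Lemma~\ref{L:types}.

We do not know whether there is a counterexample of small arity, or one of bounded width.

\appendix

\section{Decoding a Labeling}\label{app:decode}

\begin{proof}[Proof of Lemma~\ref{L:decode}]
All norms are taken on $\mu$-biased strings. Let $S$ be the noise operator that keeps each bit with probability $\rho=\sqrt{1-\gamma}$ and otherwise resamples it with bias $\mu$. Then $T_\mu=S^2$ and $D_jS=\rho\, SD_j$.

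Each value of a bit has probability at least $1/4$. The hypercontractivity theorem for product spaces~\cite[Chapter 10]{OD14} gives $\|Sh\|_p\le\|h\|_2$ for $p>2$, provided that $\rho\le(p-1)^{-1/2}(1/4)^{1/2-1/p}$. This condition holds for some $p\in(2,3]$ that depends only on $\gamma$.

For $g$ with values in $[-1,1]$, put $I_j(g)=\|D_jSg\|_2^2$. This is a convex function of $g$ and is at most $1$. The biased Fourier expansion gives
\[
\sum_jI_j(g)=\frac1{1-\mu^2}\sum_{K\subseteq[R]}|K|(1-\gamma)^{|K|}\,\hat g(K)^2\le\frac43\cdot\frac1{e\gamma}\le\frac1\gamma .
\]
Since $|D_jT_\mu g|\le1$, we also have
\[
\|D_jT_\mu g\|_3^3\le\|D_jT_\mu g\|_p^p\le\|S(D_jSg)\|_p^p\le I_j(g)^{p/2}.
\]
Therefore
\[
\theta_\mu(g)\le\frac1\gamma\max_jI_j(g)^{p/2-1}\le\frac1\gamma .
\]

It follows that $\theta_\mu(g_u)\ge\tau/2$ with probability at least $\tau\gamma/2$ over $u$. Each such $u$ has a label $j$ with $I_j(g_u)\ge\kappa$, where $\kappa=(\tau\gamma/2)^{2/(p-2)}$. We set $\ell(u)=j$. By convexity, the average of $I_{\pi_{uv}(j)}(g_v)$ over the edges $uv$ at $u$ is at least $\kappa$. So $I_{\pi_{uv}(j)}(g_v)\ge\kappa/2$ for at least a $\kappa/2$-fraction of these edges.

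Each $v\in V$ has at most $2/(\gamma\kappa)$ labels $j'$ with $I_{j'}(g_v)\ge\kappa/2$. Give $v$ one of them at random, and label all remaining vertices arbitrarily. The expected fraction of satisfied edges is at least
\[
\eta_0=\frac{\tau\gamma}2\cdot\frac\kappa2\cdot\frac{\gamma\kappa}2 . \qedhere
\]
\end{proof}

\section{Analysis of Borel Rounding}\label{app:borel}

\begin{proof}[Proof of Theorem~\ref{T:borel}]
Consider the linear program that assigns a point of $\Delta_A$ to each variable and minimizes the weighted average, over the constraints, of the $\ell_1$ distance from the tuple of points to the polytope of exact tuples. If the strong value is at least $1-\eps$, its optimum is $O(\eps)$.

Partition $\Delta_A$ by a grid of half-open cubes of side $2^{-n}$, and let $\mathcal G_n$ be the finite set of maps $\Delta_A\to B$ that are constant on each cell. Note that $\mathcal G_n\subseteq\mathcal G_{n+1}$. For fixed $n$, we can solve the linear program, apply every map in $\mathcal G_n$ and return the best assignment, all in polynomial time. We claim that for some $n$ this achieves weak value at least $1-\delta$ whenever the optimum is at most $1/n$.

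Suppose not. For each $n$, take an instance and a solution of cost at most $1/n$ on which every map in $\mathcal G_n$ achieves less than $1-\delta$. Let $\Lambda_n$ be the joint law of the relation pair and the tuple of points of a random constraint. These measures live on one compact space, so a subsequence converges weakly to some $\Lambda$. The distance to the exact tuples is a continuous function, so $\Lambda$ is supported on exact tuples.

Let $c$ be the Borel rounding map. By the regularity of finite Borel measures, there are compact sets $K_b\subseteq c^{-1}(b)$, for $b\in B$, such that with $\Lambda$-probability greater than $1-\delta$ every point of the tuple lies in $\bigcup_bK_b$. The sets $K_b$ are disjoint, so they have open neighborhoods $O_b$ at positive distance from one another. Hence for some $n_0$ there is a map $c'\in\mathcal G_{n_0}$ that equals $b$ on $O_b$ for every $b$.

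Consider the event that the tuple lies in $O_{b_1}\times\dots\times O_{b_k}$ for some $(b_1,\dots,b_k)$ in the weak relation of the constraint. This event is open. It has $\Lambda$-probability greater than $1-\delta$, because $c$ is a rounding map. By weak convergence, it has $\Lambda_n$-probability greater than $1-\delta$ for all large $n$ in the subsequence. On this event $c'$ satisfies the constraint. Since $c'\in\mathcal G_n$ for $n\ge n_0$, this is a contradiction.
\end{proof}

\end{document}
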